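\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ci}{C^{\infty}}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Isom}{Isom}

\title[Rigidity of smooth horospherical foliations]
{Rigidity of smooth horospherical foliations for nonpositively curved manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

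\begin{document}

\begin{abstract}
We study complete manifolds of nonpositive curvature whose horospherical
foliation is $\Ci$. We prove that such a manifold of finite volume is either
flat or locally symmetric of negative curvature. No compactness, pinching,
or hyperbolicity is assumed. For a nonflat manifold of arbitrary volume with
nonwandering geodesic flow, we obtain a $\Ci$ conjugacy to the geodesic flow
of a locally symmetric manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of the horospherical foliation on the unit
tangent bundle of a complete manifold of nonpositive curvature. We determine
all manifolds of finite volume for which this foliation is $\Ci$: they are
the flat manifolds and the locally symmetric manifolds of negative curvature.

For a \emph{closed} manifold of \emph{negative} curvature, the geodesic flow is
Anosov and the horospherical foliation is its strong stable foliation. In
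general this foliation is only H\"older continuous, and its smoothness forces
the metric to be locally symmetric. This was proved for surfaces by Ghys
\cite{Gh} and Hurder and Katok \cite{HK}, and under additional assumptions in
higher dimensions by Kanai \cite{Ka}, Feres and Katok \cite{FK}, and Feres
\cite{Fe}. The general case has two parts. Benoist, Foulon, and Labourie
\cite{BFL} constructed a smooth conjugacy to a locally symmetric geodesic flow,
and Besson, Courtois, and Gallot \cite{BCG} showed that the two manifolds are
then isometric. Hamenst\"adt's theorem \cite{Ha}, combined with the recent
proof of Katok's entropy conjecture \cite{OAI}, lowers the required regularity
to $C^2$.

All these results rely on the Anosov property of a flow on a compact manifold.
Their applications beyond negative curvature, such as those of Knieper
\cite{Kn} and Zimmer \cite{Zi} to harmonic and asymptotically harmonic
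manifolds, proceed by first verifying this property. For noncompact manifolds of
finite volume, entropy rigidity was established by Boland, Connell, and Souto
\cite{BCS} and Storm \cite{St}, and under a curvature normalization by Peign\'e
and Sambusetti \cite{PS}. The first two papers start from a given locally
symmetric model. To our knowledge, it has remained open whether smoothness of
the horospherical foliation produces such a model when the manifold has cusps,
or when some curvatures vanish.

We answer both questions affirmatively. We impose no lower bound on the
curvature, no negative upper bound, and no uniformity on the derivatives of the
foliation. In this generality the geodesic flow need not be uniformly hyperbolic,
the manifold need not be tame, and two points at infinity need not be joined
by a geodesic (see Nguyen Phan \cite{NP}). As in \cite{BFL}, we start from
Kanai's geometric structure and Gromov's open-dense theorem, which give Killing
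fields on an open dense set of geodesics. From there our approach is different.
We show that these fields are invariant under stable holonomy, and so descend
to the sphere at infinity, which is compact even when the manifold is not.
We then identify the group they generate, and recover the geodesic flow from it.

The results are formulated in Section~\ref{sec:results}, and their proofs
occupy Sections~\ref{sec:conj} and~\ref{sec:isom}. Section~\ref{sec:prelim}
fixes the notation and states the published theorems that we use.

\section{Preliminaries}\label{sec:prelim}

\subsection{Busemann functions and the horospherical foliation}\label{ss:buse}

Throughout the paper, $M$ is a complete connected $\Ci$ Riemannian manifold of
dimension $n\ge2$ and sectional curvature $K\le0$. We denote by $X$ its universal
cover, by $\Gamma$ the group of deck transformations, by
$\pi\colon T^1X\to X$ the unit tangent bundle, and by $\varphi^t$ the geodesic
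flow. The canonical contact form is $\lambda_v(w)=\langle v,d\pi(w)\rangle$.
We refer to Ballmann \cite{Ba} for the background.

Let $S$ be the sphere at infinity of $X$, and let $S^{(2)}\subset S\times S$ be
the set of pairs of distinct points. The geodesic of a vector $v\in T^1X$ has
forward and backward endpoints $v^+\ne v^-$ in $S$. For $x\in X$ and $\xi\in S$,
we write $v(x,\xi)$ for the unit vector at $x$ with forward endpoint $\xi$.

Fix $o\in X$, and let $b(\cdot,\xi)$ be the Busemann function of $\xi$ that
vanishes at $o$. It is convex and $C^2$, and its gradient is $-v(\cdot,\xi)$
(Heintze and Im Hof \cite{HI}). Let $U(v)$ be the Hessian of $b(\cdot,v^+)$ at
$\pi v$, viewed as a symmetric endomorphism. Then $U(v)\ge0$ and $U(v)v=0$.
For $u\perp v$, the Jacobi field with initial data $(u,-U(v)u)$ is bounded in
forward time. Along the flow $U$ satisfies the Riccati equation
\begin{equation}\label{eq:riccati}
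   U'=U^2+R(\,\cdot\,,v)v .
\end{equation}

The leaves of the \emph{horospherical foliation} are the inward unit normal
bundles of the horospheres. In the horizontal-vertical splitting, the tangent
space to the leaf through $v$ is
$$E^s(v)=\{(u,-U(v)u):u\perp v\}.$$

\begin{definition}
The horospherical foliation is \emph{smooth} if the distribution $E^s$ is $\Ci$,
or equivalently if $U(v)$ is a $\Ci$ function of $v$.
\end{definition}

For an Anosov geodesic flow, this is the same as smoothness of the Anosov
splitting, since $v\mapsto -v$ interchanges the stable and unstable distributions.

For $(\xi,\eta)\in S^{(2)}$ we set
\begin{equation}\label{eq:G}
   G(\xi,\eta)=-\inf_{x\in X}\big(b(x,\xi)+b(x,\eta)\big)\in[0,\infty].
\end{equation}
If a geodesic joins $\eta$ to $\xi$, then its points are critical for the convex
function in \eqref{eq:G}, so the infimum is attained there. For an isometry
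$\gamma$, the difference $\beta(\gamma,\xi)=b(\gamma x,\gamma\xi)-b(x,\xi)$ does
not depend on $x$, and
\begin{equation}\label{eq:Gcocycle}
   G(\gamma\xi,\gamma\eta)=G(\xi,\eta)-\beta(\gamma,\xi)-\beta(\gamma,\eta).
\end{equation}

\subsection{Rank and recurrence}

A vector $v$ is \emph{regular} if there is no nonzero parallel Jacobi field
perpendicular to its geodesic. Equivalently, $U(v)+U(-v)$ is positive definite on
$v^\perp$. The manifold has \emph{rank one} if a regular vector exists, and
\emph{higher rank} otherwise.

We say that the geodesic flow of $M$ is \emph{nonwandering} if every vector in
$T^1M$ is nonwandering. This is equivalent to the duality condition for $\Gamma$
\cite[Section III.1]{Ba}. By Poincar\'e recurrence, it holds if $M$ has finite
volume. Neither of the next two theorems requires a lower bound on the curvature.

\begin{theorem}[{\cite{Ba82}, \cite[Section III.3]{Ba}}]\label{thm:axial}
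Suppose that $M$ has rank one and its geodesic flow is nonwandering. Then for
any nonempty open sets $A,A'\subset S$ there is $\gamma\in\Gamma$ with distinct
fixed points $\gamma^+\in A$ and $\gamma^-\in A'$ such that, as $k\to+\infty$,
$\gamma^{\pm k}\to\gamma^\pm$ uniformly on compact subsets of
$S\setminus\{\gamma^\mp\}$.
\end{theorem}

We call such elements \emph{axial}. The theorem implies that every $\Gamma$-orbit
in $S$ is dense. The second result is the rank rigidity theorem of Ballmann and
of Burns and Spatzier, in the form due to Eberlein and Heber.

\begin{theorem}[{\cite{EH}, \cite[Theorem C]{Ba}}]\label{thm:rank}
Suppose that $M$ has higher rank and its geodesic flow is nonwandering. Then $X$
is a nontrivial Riemannian product or a symmetric space of noncompact type and
higher rank.
\end{theorem}

\subsection{Local homogeneity}\label{ss:gromov}

Let $P$ be a connected open subset of a product of two $\Ci$ manifolds, with
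local coordinates $(\xi,\eta)$. Let $G$ be a $\Ci$ function on $P$ for which
\begin{equation}\label{eq:omega}
   \omega=\sum_{i,j}\frac{\partial^2G}{\partial\xi_i\,\partial\eta_j}\,
   d\xi_i\wedge d\eta_j
\end{equation}
is nondegenerate. A \emph{local automorphism} is a local diffeomorphism of the
form $(\xi,\eta)\mapsto(f(\xi),f'(\eta))$ that preserves $\omega$. A local
\emph{Killing field} is a vector field whose local flow consists of local
automorphisms. It has the form $(Y(\xi),Y'(\eta))$, and we call $Y$ and $Y'$ its
first and second components.

Replacing the wedge in \eqref{eq:omega} by the symmetric product gives a
pseudo-Riemannian metric, whose Levi-Civita connection is the Kanai connection
\cite{Ka}. Local automorphisms are the local isometries that preserve the two
coordinate foliations. Thus we have a rigid geometric structure of algebraic type,
and Gromov's open-dense theorem applies (see also Benoist \cite{Be} and
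Pecastaing \cite{Pe}).

\begin{theorem}[{\cite[3.3.A]{Gr}}]\label{thm:gromov}
If the pseudogroup of local automorphisms has a dense orbit in $P$, then it has
an open dense orbit $\Omega$. The local Killing fields span the tangent space at
every point of $\Omega$.
\end{theorem}

On a connected set, a Killing field is determined by its $1$-jet at any point.
The space of germs of Killing fields has the same finite dimension at all points of
$\Omega$. Hence every point of $\Omega$ has a connected neighborhood
$A\times A'\subset\Omega$ on which all these germs, at all points, extend uniquely
to Killing fields. We call such a neighborhood a \emph{box}.

\subsection{Symmetric spaces of rank one}\label{ss:sym}

Let $X_0$ be a symmetric space of negative curvature and dimension $n$, let $L$
be the identity component of $\Isom(X_0)$, and let $\g$ be its Lie algebra. The
objects of Section~\ref{ss:buse} for $X_0$ carry the index $0$. The functions
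$b_0$, $\beta_0$, and $G_0$ are $\Ci$, and $G_0\to+\infty$ at the diagonal.

Every automorphism of $\g$ is induced by a unique isometry of $X_0$. Distinct
points at infinity have distinct stabilizers in $L$. For two such points $p\ne q$,
the isotropy algebra of $p$ is $\mathfrak m\oplus\mathfrak a\oplus\mathfrak n$.
Here $\mathfrak m$ generates a compact group fixing $p$ and $q$, the line
$\mathfrak a$ generates the translations along the geodesic from $q$ to $p$, and
$[\mathfrak a,\mathfrak n]=\mathfrak n$.

The Gromov product at $y\in X_0$ is given by
$$2(\xi|\eta)_y=b_0(y,\xi)+b_0(y,\eta)+G_0(\xi,\eta).$$
It is nonnegative, and it vanishes if $y$ lies on the geodesic from $\eta$ to
$\xi$. There is a constant $\delta$ such that
\begin{equation}\label{eq:hyp}
   \min\{(\xi|\zeta)_y,\,(\zeta|\eta)_y\}\le(\xi|\eta)_y+\delta .
\end{equation}

The Hessian of $b_0(\cdot,\xi)$ is positive definite on the orthogonal complement
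of the gradient, and its trace is a constant $h>0$. Let $\theta_y$ be the
probability measure at infinity invariant under the stabilizer of $y$. Then
$\theta_y=e^{-hb_0(y,\cdot)}\theta$, where $\theta$ corresponds to the base point.
The following inequality is due to Besson, Courtois, and Gallot. Its proof for the
Cayley hyperbolic plane was corrected by Ruan.

\begin{theorem}[{\cite[Appendice B]{BCG}, \cite{Ru}}]\label{thm:bcg}
Let $n\ge3$, let $y\in X_0$, and let $\mu$ be a probability measure equivalent to
$\theta$. Consider the quadratic forms
$$
  H=\int db_0(y,\xi)^2\,d\mu(\xi),\qquad N=\int\Hess b_0(y,\xi)\,d\mu(\xi)
$$
on $T_yX_0$. Then $(\det H)^{1/2}\le(\sqrt n/h)^n\det N$, and equality implies
$H=\frac1n\Id$.
\end{theorem}

\section{Main results}\label{sec:results}

We begin with the classification of the geodesic flows. It does not require the
volume to be finite.

\begin{theorem}\label{thm:conj}
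Let $M$ be a complete connected manifold of nonpositive curvature. Suppose that:
\begin{enumerate}
\item The geodesic flow of $M$ is nonwandering.
\item The horospherical foliation of $M$ is smooth.
\end{enumerate}
If $M$ is not flat, then there are a complete locally symmetric manifold $M_0$ of
negative curvature and a $\Ci$ diffeomorphism $\Phi\colon T^1M\to T^1M_0$ that
conjugates the geodesic flows and preserves the canonical contact forms.
\end{theorem}

In finite volume the first assumption is automatic, and we can determine the
metric itself.

\begin{theorem}\label{thm:isom}
Let $M$ be a complete connected manifold of nonpositive curvature and finite
volume. The horospherical foliation of $M$ is smooth if and only if $M$ is flat or
locally symmetric of negative curvature.
\end{theorem}

In particular, a negatively curved manifold of finite volume with cusps is locally
symmetric whenever its stable distribution is $\Ci$. In arbitrary volume, several
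forms of hyperbolicity follow from the smoothness.

\begin{corollary}\label{cor:hyp}
Let $M$ be a nonflat manifold satisfying the assumptions of
Theorem~\ref{thm:conj}. Then $X$ is Gromov hyperbolic, any two points at infinity
are joined by a unique geodesic, and every vector is regular.
\end{corollary}

\begin{remark}
Assumption (1) cannot be omitted. Take a negatively curved metric on $\R^n$ that
is hyperbolic outside a compact set. Every geodesic eventually leaves this set, so
$U$ is smooth by \eqref{eq:riccati}. However, the curvature need not be constant.
Under assumption (1), we prove that $M$ is isometric to $M_0$ only when the volume
is finite.
\end{remark}

\section{Proof of Theorem~\ref{thm:conj}}\label{sec:conj}

\subsection{Outline of the proof}

In Section~\ref{ss:rank} we exclude higher rank. In Section~\ref{ss:smooth} we give
$S$ a smooth structure and show that $G$ defines a symplectic form on an open set
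of pairs. Gromov's theorem then provides Killing fields on an open dense set
$\Omega\subset S^{(2)}$.

The main step is carried out in Sections~\ref{ss:open} and~\ref{ss:killing}.
Contraction by axial elements shows that $\Omega$ contains a dense family of entire
leaves. It follows that the first components of the Killing fields at $(\xi,\eta)$
do not depend on $\eta$, and we obtain a finite-dimensional Lie algebra of global
vector fields on $S$.

In Section~\ref{ss:group} we show that this is the algebra of a symmetric space
$X_0$ with boundary $S$. In Section~\ref{ss:gp} we prove that $G$ agrees with $G_0$
up to a normalization of the Busemann functions. The conjugacy is constructed
in Section~\ref{ss:phi}.

\subsection{Reduction to rank one}\label{ss:rank}

\begin{lemma}
If $M$ has higher rank, then it is flat.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:rank}. Suppose that $X$ is symmetric of noncompact type
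and higher rank. On the unit sphere of a maximal flat we have
$\tr U(v)=\sum m_\alpha|\alpha(v)|$, where the sum is over the positive roots and
$m_\alpha$ are their multiplicities. This function is not differentiable at singular
vectors, which contradicts the smoothness of $U$.

Thus $X=X_1\times X_2$. Let $e_i\in T^1X_i$, and let $U_i$ be the tensor of $X_i$.
For $0\le t\le\pi/2$, the Busemann function of $e_1\cos t\pm e_2\sin t$ is the
combination of those of $e_1$ and $\pm e_2$ with coefficients $\cos t$ and $\sin t$.
Hence
$$
  \tr U(e_1\cos t\pm e_2\sin t)=\cos t\,\tr U_1(e_1)+\sin t\,\tr U_2(\pm e_2).
$$
Differentiability at $e_1$ gives $\tr U_2(e_2)+\tr U_2(-e_2)=0$. Since $U_2\ge0$, we
get $U_2=0$, and similarly $U_1=0$. By \eqref{eq:riccati}, both factors are flat.
\end{proof}

From now on $M$ has rank one, so Theorem~\ref{thm:axial} applies.

\subsection{The smooth structure at infinity}\label{ss:smooth}

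We give $S$ the smooth structure of $T^1_oX$.

\begin{lemma}
The map $(x,\xi)\mapsto v(x,\xi)$ is a $\Ci$ diffeomorphism from $X\times S$ to
$T^1X$. The function $b$ is $\Ci$ on $X\times S$, and $\Gamma$ acts on $S$ by $\Ci$
diffeomorphisms.
\end{lemma}

\begin{proof}
Along the geodesic $c$ from $o$ to $x$, the field $w(t)=v(c(t),\xi)$ solves the
equation $w'=-U(w)\dot c$, whose coefficients are smooth. Solving it forward and
backward shows that the map and its inverse are smooth. Then $b$ is smooth since
$\nabla_xb=-v(x,\xi)$ and $b(o,\xi)=0$. Finally,
$\gamma\xi=(d\gamma\,v(o,\xi))^+$.
\end{proof}

Thus the endpoint map $e(v)=(v^+,v^-)$ is smooth. Let $P\subset S^{(2)}$ be the
image of the set of regular vectors. It is nonempty, $\Gamma$-invariant, and
\emph{symmetric}, ie, invariant under the flip $(\xi,\eta)\mapsto(\eta,\xi)$.

\begin{proposition}
The set $P$ is open, $G$ is $\Ci$ on $P$, and the form $\omega$ given by
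\eqref{eq:omega} is nondegenerate and $\Gamma$-invariant.
\end{proposition}

\begin{proof}
The kernels of the differentials of $v\mapsto v^+$ and $v\mapsto v^-$ are the graphs
of $-U(v)$ and $U(-v)$ over $T_{\pi v}X$. Hence the kernel of $de$ is isomorphic to
that of $U(v)+U(-v)$, and $e$ is a submersion exactly at the regular vectors. So $P$
is open. Since
$$G(e(v))=-b(\pi v,v^+)-b(\pi v,v^-),$$
the function $G$ is smooth on $P$.

When we differentiate this identity, the two derivatives in $x$ cancel. This gives
$$
   d_\xi G\big(\xi,\,v(x,\xi)^-\big)=-d_\xi b(x,\xi)
$$
whenever $v(x,\xi)$ is regular. Evaluate both sides on a nonzero vector
$\zeta\in T_\xi S$ and differentiate in $x$ in a direction $u$. The right side
becomes $\langle\partial_\zeta v(x,\xi),u\rangle$. This is nonzero for some $u$,
because $\xi\mapsto v(x,\xi)$ is a diffeomorphism onto $T^1_xX$. Hence $\zeta$ is not
in the kernel of the mixed derivative of $G$, and $\omega$ is nondegenerate. Its
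invariance follows from \eqref{eq:Gcocycle}.
\end{proof}

\subsection{Invariant open sets of pairs}\label{ss:open}

For $V\subset S^{(2)}$ we denote
$$
  \Lambda(V)=\{p\in S:\ (p,\eta)\in V\text{ for all }\eta\ne p\}.
$$

\begin{lemma}\label{lem:open}
Let $V\subset S^{(2)}$ be nonempty, open, and $\Gamma$-invariant. Then $\Lambda(V)$
is dense in $S$, the set $V$ is dense in $S\times S$, and $V$ projects onto the first
factor. If $V$ is symmetric, then it is connected.
\end{lemma}

\begin{proof}
Take an axial $\gamma$ with $(\gamma^+,\gamma^-)\in V$. For $\eta\ne\gamma^+$ the
points $\gamma^{-k}(\gamma^+,\eta)$ converge to $(\gamma^+,\gamma^-)$, so
$(\gamma^+,\eta)\in V$. Thus $\Lambda(V)$ is nonempty. It is $\Gamma$-invariant and
hence dense, and so $V$ is dense. The projection of $V$ is open and invariant, and
therefore equals $S$.

If $V$ is symmetric, it contains the connected sets
$\{p\}\times(S\setminus\{p\})$ and $(S\setminus\{q\})\times\{q\}$ for all
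$p,q\in\Lambda(V)$. These two sets meet when $p\ne q$. So the union of all of them is
connected, and it is dense in $V$.
\end{proof}

By the lemma, $P$ is connected. By the lemma and the Baire theorem, $\Gamma$ has a
dense orbit in $P$. Hence Theorem~\ref{thm:gromov} gives an open dense orbit
$\Omega\subset P$ of the local automorphisms, which is $\Gamma$-invariant. The flip
changes $\omega$ to $-\omega$, so it takes $\Omega$ to an open dense orbit, which must
be $\Omega$. Thus $\Omega$ is symmetric and connected. We write
$\Lambda=\Lambda(\Omega)$.

A leaf $\{\xi\}\times S$ may meet $\Omega$ in a disconnected set. The next lemma shows
that this does not obstruct passing to the leaf space.

\begin{lemma}\label{lem:descend}
Let $\Psi$ be a $\Ci$ map from $\Omega$ to a manifold which is locally independent of
$\eta$. Then $\Psi(\xi,\eta)=\psi(\xi)$ for a $\Ci$ map $\psi$ defined on all of $S$.
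\end{lemma}

\begin{proof}
Let $(\xi,\eta)$ and $(\xi,\eta')$ be in $\Omega$, and take $p_k\in\Lambda$ converging
to $\xi$. The map $\Psi$ is constant on the connected set
$\{p_k\}\times(S\setminus\{p_k\})$, so $\Psi(p_k,\eta)=\Psi(p_k,\eta')$ for large $k$.
In the limit, $\Psi(\xi,\eta)=\Psi(\xi,\eta')$. It remains to recall that $\Omega$ is
open and projects onto $S$.
\end{proof}

\begin{lemma}\label{lem:exact}
Let $\Psi$ be a $\Ci$ function on $\Omega$ such that $d\Psi=a(\xi)+a(\eta)$, where $a$
is a $\Ci$ one-form on $S$. Then $\Psi(\xi,\eta)=u(\xi)+u(\eta)$ for a unique $\Ci$
function $u$ on $S$.
\end{lemma}

\begin{proof}
The form $a$ is closed, since locally it is $d_\xi\Psi$ with $\eta$ fixed. If $n\ge3$,
it is exact. If $n=2$, take $p_1,p_2,p_3\in\Lambda$ in cyclic order. Moving one
coordinate at a time, we obtain a loop in $\Omega$ through
$$
 (p_1,p_2),\ (p_1,p_3),\ (p_2,p_3),\ (p_2,p_1),\ (p_3,p_1),\ (p_3,p_2),\ (p_1,p_2)
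$$
along which each coordinate goes once around $S$ in the positive direction. Hence
$2\int_Sa=0$, and $a$ is again exact. Since $\Omega$ is connected, a suitable primitive
of $a$ is the required function. Uniqueness follows from the density of $\Omega$.
\end{proof}

\subsection{Killing fields descend to the sphere at infinity}\label{ss:killing}

\begin{proposition}\label{prop:global}
There is a finite-dimensional Lie algebra $\g$ of $\Ci$ vector fields on $S$ which
spans $TS$ and is normalized by $\Gamma$. There is a $\Gamma$-invariant subalgebra
$\kk\subset\g\oplus\g$, projecting onto each summand, whose germs at any point of
$\Omega$ are exactly the germs of Killing fields.
\end{proposition}

\begin{proof}
For $z=(\xi,\eta)\in\Omega$, let $E^k_z$ be the space of $k$-jets at $\xi$ of the first
components of the Killing fields defined near $z$. Local automorphisms act transitively
on $\Omega$, so $\dim E^k_z$ does not depend on $z$. This dimension is bounded and
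nondecreasing in $k$. We fix $r$ such that $\dim E^{r+1}_z=\dim E^r_z$.

On a box $A\times A'$, let $\g_A$ be the Lie algebra of first components of Killing
fields. It spans $TA$, and $E^k_{(\xi,\eta)}$ is the space of $k$-jets of $\g_A$ at
$\xi$. Hence $E^k_{(\xi,\eta)}$ is smooth in $\xi$ and locally independent of $\eta$.
By Lemma~\ref{lem:descend}, these spaces form a smooth $\Gamma$-invariant subbundle
$E^k$ of the bundle of $k$-jets of vector fields on $S$. The projection
$E^{r+1}\to E^r$ is an isomorphism.

We call a local vector field $Y$ on $S$ a \emph{solution} if its $(r+1)$-jet lies in
$E^{r+1}$ at every point. The $(r+1)$-jet of a solution is a smooth linear function of
its $r$-jet. So along any curve the $r$-jet satisfies a linear homogeneous ordinary
differential equation, and a solution on a connected set is determined by its $r$-jet
at one point. The elements of $\g_A$ are solutions and realize all of $E^r$ at each point
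of $A$. Therefore the germs of solutions at the points of $A$ are precisely the germs of
elements of $\g_A$. We conclude that the solutions form a locally constant
$\Gamma$-invariant sheaf of Lie algebras on $S$.

If $n\ge3$, then $S$ is simply connected, and the sheaf is constant. For $n=2$ we prove
this in Lemma~\ref{lem:circle} below. Let $\g$ be the algebra of global solutions.

Both components of a Killing field on a box are solutions, the second one by symmetry.
Hence they extend uniquely to elements of $\g$. In this way the Killing germs at $z$ form
a subalgebra $\kk_z\subset\g\oplus\g$ that projects onto each summand. It is constant on
boxes, and so it is constant on the connected set $\Omega$.
\end{proof}

\begin{lemma}\label{lem:circle}
If $n=2$, the sheaf of solutions is constant.
\end{lemma}

\begin{proof}
On the universal cover $\R$ of $S$, the solutions form a finite-dimensional transitive Lie
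algebra $\tilde\g$. By Lie's classification of such algebras on the line, there is a local
diffeomorphism $D\colon\R\to\R P^1$ such that $\tilde\g$ is the pullback of the algebra of
translations, the affine algebra, or $\mathfrak{sl}(2,\R)$. In the first two cases $D$ takes
values in the affine line. Any diffeomorphism $f$ normalizing $\tilde\g$ satisfies
$D\circ f=\hat f\circ D$ for a unique $\hat f\in PGL(2,\R)$, which is affine in the first
two cases.

Let $\gamma$ be axial. Passing to its square, we assume that it preserves orientation. Let
$f$ be the lift of $\gamma$ that fixes the lifts of $\gamma^+$. It commutes with the
generator $T$ of the deck group. In the first two cases $D$ is injective, so $\hat f$ is an
affine map with infinitely many fixed points. Then $f=\Id$, which is impossible.

In the third case, $D(\tilde p)$ is the unique attracting fixed point of $\hat f$ for any
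lift $\tilde p$ of $\gamma^+$. Hence $\hat T$ fixes $D(\tilde p)$. As $\gamma$ varies, the
points $\tilde p$ are dense in $\R$. Thus $\hat T=\Id$, and $T$ acts trivially on $\tilde\g$.
\end{proof}

\subsection{The symmetric space}\label{ss:group}

Since $S$ is compact, $\g$ generates a connected Lie group $L$ of diffeomorphisms of $S$
(Palais \cite{Pa}). It is transitive on $S$ and normalized by $\Gamma$. We identify $L$ by an
argument from Furstenberg's boundary theory \cite{Fu}.

\begin{proposition}\label{prop:group}
The group $L$ is the identity component of $\Isom(X_0)$ for a symmetric space $X_0$ of
negative curvature, and $S$ is $L$-equivariantly diffeomorphic to the boundary of $X_0$. Under
this identification, the action of $\Gamma$ on $S$ is induced by an isometric action on $X_0$.
\end{proposition}

\begin{proof}
First we note that a nonempty closed $\Gamma$-invariant set of probability measures on $S$
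contains all Dirac masses. Indeed, let $\mu$ belong to this set, let $A\subset S$ be nonempty
and open, and let $\varepsilon>0$. Choose a nonempty open set $A'$ with $\mu(A')<\varepsilon$,
and an axial $\gamma$ with $\gamma^+\in A$ and $\gamma^-\in A'$. Then
$\gamma^k_*\mu(A)>1-\varepsilon$ for large $k$.

The radical of $L$ is amenable and normalized by $\Gamma$, so its invariant measures form such
a set. Hence the radical fixes every point and is trivial. The same applies to the center. Thus
$L$ is semisimple with trivial center.

Let $Q$ be a minimal parabolic subgroup of $L$, and consider the measures fixed by some conjugate
of $Q$. This set is nonempty since $Q$ is amenable, and closed since $L/Q$ is compact. It is
$\Gamma$-invariant since automorphisms of $L$ permute the conjugates of $Q$. It follows that $Q$
fixes a point, so $S=L/Q'$ for a parabolic subgroup $Q'$. As the action is effective, $Q'$
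contains no simple factor of $L$. In particular, there are no compact factors.

The sum of the mod $2$ Betti numbers of $L/Q'$ equals the number of Bruhat cells
\cite[Section 4]{DKV}. This number is a product over the simple factors. A factor of real rank
$s$ contributes the cardinality of a nonzero orbit of its Weyl group in $\R^s$. Such an orbit
spans $\R^s$ and has sum zero, so it has at least $s+1$ elements. For a sphere the product is
$2$. Therefore $L$ is simple of real rank one and $Q'=Q$, which proves the first statement.

Conjugation by $\gamma\in\Gamma$ is an automorphism of $L$, so it is induced by a unique isometry
$\rho(\gamma)$ of $X_0$. The diffeomorphism $\rho(\gamma)^{-1}\gamma$ of $S$ commutes with $L$.
It is the identity, since distinct points have distinct stabilizers.
\end{proof}

Note that $\dim X_0=\dim S+1=n$. From now on we omit $\rho$ from the notation.

\begin{lemma}
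The algebra $\kk$ is the diagonal $\{(Y,Y):Y\in\g\}$.
\end{lemma}

\begin{proof}
The set of $Y$ with $(Y,0)\in\kk$ is an ideal in the simple algebra $\g$. Suppose that it is all
of $\g$. Take $(\xi,\eta)\in\Omega$ and $Y\in\g$ that vanishes at $\xi$ and has a nonzero linear
part $DY$ there. The Lie derivative of $\omega$ along $(Y,0)$, evaluated on $\zeta\in T_\xi S$ and
$\zeta'\in T_\eta S$, is $\omega(DY\zeta,\zeta')$. It is not identically zero, a contradiction.
So this ideal is zero, and the same holds for the other summand.

Thus $\kk$ is the graph of an automorphism of $\g$ that commutes with $\Gamma$. The corresponding
isometry of $X_0$ commutes with $\Gamma$, and hence fixes $\gamma^+$ for every axial $\gamma$.
These points are dense in $S$, so the automorphism is the identity.
\end{proof}

\subsection{The Gromov products coincide}\label{ss:gp}

For $Y\in\g$ and a function $\Psi$ on $\Omega$, we write $Y\Psi$ for the derivative of $\Psi$ along
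$(Y,Y)$.

\begin{proposition}\label{prop:gp}
After rescaling the metric of $X_0$, there is a $\Ci$ function $u$ on $S$ such that
$$G(\xi,\eta)=G_0(\xi,\eta)+u(\xi)+u(\eta)\quad\text{on }\Omega.$$
\end{proposition}

\begin{proof}
Let $Y\in\g$. Since $(Y,Y)$ preserves $\omega$, the mixed derivatives of $YG$ vanish on $\Omega$.
By Lemma~\ref{lem:descend}, $d_\xi(YG)$ is a smooth one-form on $S$. The function $YG$ is symmetric,
so Lemma~\ref{lem:exact} gives a unique smooth function $\alpha_Y$ on $S$ with
$$YG(\xi,\eta)=\alpha_Y(\xi)+\alpha_Y(\eta).$$
By uniqueness, $\alpha_Y$ is linear in $Y$ and
\begin{equation}\label{eq:liecocycle}
   \alpha_{[Y,Z]}=Y\alpha_Z-Z\alpha_Y .
\end{equation}
By \eqref{eq:Gcocycle} for $X_0$, the same identities hold for $G_0$ with the functions
$\alpha^0_Y(\xi)=-\frac{d}{dt}\big|_{t=0}\beta_0(\exp tY,\xi)$.

Fix distinct points $p,q\in\Lambda$, and decompose the isotropy algebra of $p$ as
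$\mathfrak m\oplus\mathfrak a\oplus\mathfrak n$. By \eqref{eq:liecocycle}, the functional
$Y\mapsto\alpha_Y(p)$ on this algebra vanishes on commutators, and hence on $\mathfrak n$. We claim
that it also vanishes on $\mathfrak m$. The function
$$f(\xi)=G(\xi,p)-G(\xi,q)$$
is smooth on all of $S\setminus\{p,q\}$, because $p,q\in\Lambda$. A field $Y\in\mathfrak m$ vanishes
at $p$ and $q$, so $Yf$ is the constant $\alpha_Y(p)-\alpha_Y(q)$. The orbits of $Y$ in
$S\setminus\{p,q\}$ are relatively compact in this set, so the constant is zero. On the other hand,
$\alpha_Y(p)+\alpha_Y(q)=YG(p,q)=0$. This proves the claim.

The same reasoning applies to $\alpha^0$. Moreover, $\alpha^0_Y(p)\ne0$ for a nonzero
$Y\in\mathfrak a$, since translations toward $p$ shift its Busemann function. Hence there is $c\in\R$
such that $\kappa_Y=\alpha_Y-c\,\alpha^0_Y$ vanishes at $p$ whenever $Y(p)=0$.

This property extends to all points of $S$. Indeed, by \eqref{eq:liecocycle} the complete vector fields
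$Y+\kappa_Y\,\partial_t$ on $S\times\R$ form a finite-dimensional Lie algebra. Their flows and the
translations in $t$ preserve this algebra and together act transitively. So the span of these fields has
constant dimension, and at $(p,0)$ this dimension is $n-1$. Thus $Y(\xi)=0$ implies $\kappa_Y(\xi)=0$,
and so $\kappa_Y=a(Y)$ for a smooth one-form $a$ on $S$.

The fields $(Y,Y)$ span the tangent spaces of $\Omega$, and therefore
$$d(G-cG_0)=a(\xi)+a(\eta).$$
By Lemma~\ref{lem:exact}, $G=cG_0+u(\xi)+u(\eta)$ on $\Omega$. We have $c\ne0$ since $\omega\ne0$. Also,
$G\ge0$, the function $u$ is bounded, and $G_0$ is unbounded from above on the dense set $\Omega$. Hence
$c>0$. Multiplying the distance in $X_0$ by $c$ completes the proof.
\end{proof}

\subsection{Smooth conjugacy of the geodesic flows}\label{ss:phi}

We renormalize the Busemann functions of $X$ by setting $B(x,\xi)=b(x,\xi)+u(\xi)$.

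\begin{lemma}\label{lem:B}
For all $x\in X$ and $(\xi,\eta)\in S^{(2)}$,
\begin{equation}\label{eq:B}
   B(x,\xi)+B(x,\eta)+G_0(\xi,\eta)\ge0,
\end{equation}
with equality if $(\xi,\eta)=(v^+,v^-)$ for some $v\in T^1_xX$. For all $\gamma\in\Gamma$,
\begin{equation}\label{eq:Bequi}
   B(\gamma x,\gamma\xi)=B(x,\xi)+\beta_0(\gamma,\xi).
\end{equation}
\end{lemma}

\begin{proof}
For $(\xi,\eta)\in\Omega$, the inequality and its equality case follow from \eqref{eq:G} and
Proposition~\ref{prop:gp}. The inequality extends by continuity, since $\Omega$ is dense. If
$v^+\in\Lambda$, then $e(v)\in\Omega$. Such vectors are dense in $T^1X\cong X\times S$, so the equality
extends to all $v$.

The difference $\sigma(\xi)=B(\gamma x,\gamma\xi)-B(x,\xi)-\beta_0(\gamma,\xi)$ is continuous and does not
depend on $x$. Comparing the equalities for $v$ and $\gamma v$, we get $\sigma(\xi)+\sigma(\eta)=0$ on
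$\Omega$. Hence $\sigma=0$.
\end{proof}

The map $w\mapsto(w^+,w^-,b_0(\pi w,w^+))$ is a diffeomorphism from $T^1X_0$ to $S^{(2)}\times\R$. We define
$\Phi\colon T^1X\to T^1X_0$ by
$$
   (\Phi v)^\pm=v^\pm,\qquad b_0(\pi\Phi v,v^+)=B(\pi v,v^+).
$$
This map is $\Ci$ and commutes with the geodesic flows. It is $\Gamma$-equivariant by \eqref{eq:Bequi}. The
equality case of \eqref{eq:B} shows that also $b_0(\pi\Phi v,v^-)=B(\pi v,v^-)$.

Next we show that $\Phi$ preserves the contact forms. By Lemma~\ref{lem:B}, the function
$\xi\mapsto B(\pi v,\xi)+G_0(\xi,v^-)$ has a minimum at $v^+$. So
$d_\xi B(\pi v,v^+)=-d_\xi G_0(v^+,v^-)$. Since the gradient of $B(\cdot,v^+)$ at $\pi v$ is $-v$, we obtain
$$
   \lambda=-d\big[B(\pi v,v^+)\big]-d_\xi G_0(v^+,v^-)\circ dv^+ .
$$
The same formula with $b_0$ in place of $B$ gives $\lambda_0$. Therefore $\Phi^*\lambda_0=\lambda$. In
particular, $\Phi$ preserves the Liouville form $\lambda\wedge(d\lambda)^{n-1}$ and is a local diffeomorphism.

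To prove that $\Phi$ is bijective we use the following estimate. It adapts an argument of Biswas \cite{Bi} for
M\"obius maps of CAT$(-1)$ boundaries.

\begin{lemma}\label{lem:bounded}
For all $v\in T^1X$ and $\zeta\in S$,
$$|B(\pi v,\zeta)-b_0(\pi\Phi v,\zeta)|\le2\delta .$$
\end{lemma}

\begin{proof}
Let $x=\pi v$, $y=\pi\Phi v$, and $D(\zeta)=B(x,\zeta)-b_0(y,\zeta)$. Then $D(v^\pm)=0$, and \eqref{eq:B} reads
$$D(\zeta)+D(\eta)+2(\zeta|\eta)_y\ge0 .$$
Since $(v^+|v^-)_y=0$, inequality \eqref{eq:hyp} shows that $(\zeta|\eta)_y\le\delta$ for at least one choice of
$\eta\in\{v^+,v^-\}$. This gives $D\ge-2\delta$ everywhere. Now let $\eta=v(x,\zeta)^-$. Then equality holds
above, so $D(\zeta)\le-D(\eta)\le2\delta$.
\end{proof}

In $X$ we have $d(x,x')=\max_\zeta|B(x,\zeta)-B(x',\zeta)|$, and likewise in $X_0$. Hence
\begin{equation}\label{eq:rough}
   |\,d(\pi v,\pi w)-d_0(\pi\Phi v,\pi\Phi w)\,|\le4\delta
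   \quad\text{for all }v,w\in T^1X .
\end{equation}
As $\Phi$ is a local diffeomorphism that preserves forward endpoints, each map
\begin{equation}\label{eq:y}
   y_\xi\colon X\to X_0,\qquad y_\xi(x)=\pi\Phi(v(x,\xi)),
\end{equation}
is a local diffeomorphism. It is proper by \eqref{eq:rough}. So it is a covering, and hence a diffeomorphism.
It follows that $\Phi$ is a diffeomorphism.

Consequently, $\Gamma$ acts freely and properly discontinuously on $T^1X_0$, and so it acts properly
discontinuously on $X_0$. The latter action is also free, since $\Gamma$ is torsion-free. Then $\Phi$ descends
to the required conjugacy, with $M_0=\Gamma\backslash X_0$. Theorem~\ref{thm:conj} is proved. \qed

\section{Proof of Theorem~\ref{thm:isom} and of Corollary~\ref{cor:hyp}}\label{sec:isom}

In a flat manifold $U=0$. In a symmetric space of negative curvature the isometry group is transitive on unit
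vectors, so $U$ is smooth. For the converse, suppose that $M$ is not flat, has finite volume, and has smooth
horospherical foliation. We keep the notation of Section~\ref{sec:conj}. Since $\Phi$ preserves the Liouville
form,
\begin{equation}\label{eq:vol}
   \Vol(M)=\Vol(M_0)<\infty .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:isom} for $n\ge3$}

We apply the barycenter method of \cite{BCG} to the probability measures $\mu_x$ proportional to
$e^{-hB(x,\cdot)}\theta$. For any $y\in X_0$ we have
$$e^{-hB(x,\cdot)}\theta=e^{-h(B(x,\cdot)-b_0(y,\cdot))}\theta_y ,$$
so \eqref{eq:Bequi} gives $\gamma_*\mu_x=\mu_{\gamma x}$. The function
$$\mathcal B_x(z)=\int_Sb_0(z,\xi)\,d\mu_x(\xi),\qquad z\in X_0,$$
has positive definite Hessian.

\begin{lemma}
The function $\mathcal B_x$ has a unique critical point $F(x)$. The map $F\colon X\to X_0$ is $\Ci$,
$\Gamma$-equivariant, and surjective.
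\end{lemma}

\begin{proof}
Fix $\xi_0\in S$ and let $y=y_{\xi_0}(x)$. By Lemma~\ref{lem:bounded}, the density of $\mu_x$ with respect to
$\theta_y$ lies between $C^{-1}$ and $C$, where $C=e^{4h\delta}$. Let $\psi=b_0(z,\cdot)-b_0(y,\cdot)$, with
positive and negative parts $\psi_\pm$. Then
$$\int\psi_-\,d\theta_y\le\frac1h\int e^{-h\psi}\,d\theta_y=\frac1h ,$$
and hence
$$
   \mathcal B_x(z)-\mathcal B_x(y)\ \ge\ C^{-1}\int\psi_+\,d\theta_y-\frac Ch
   \ \ge\ C^{-1}\int\psi\,d\theta_y-\frac Ch .
$$
The last integral depends only on $d_0(y,z)$ and is strictly convex in $z$, so it tends to infinity with
$d_0(y,z)$. Thus $\mathcal B_x$ has a unique critical point $F(x)$, and $d_0(F(x),y_{\xi_0}(x))$ is bounded
independently of $x$.

The map $F$ is equivariant by uniqueness, and smooth by the implicit function theorem. The geodesic homotopy
from $F$ to the diffeomorphism $y_{\xi_0}$ is proper. Hence $F$ has degree $\pm1$ and is surjective.
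\end{proof}

Let $H$ and $N$ be the forms of Theorem~\ref{thm:bcg} for the point $F(x)$ and the measure $\mu_x$, and let
$H'=\int d_xB(x,\xi)^2\,d\mu_x(\xi)$. Then $\tr H=\tr H'=1$ and $\tr N=h$. Differentiating the identity
$\int db_0(F(x),\xi)\,d\mu_x(\xi)=0$, we obtain for $w\in T_xX$ and $w'\in T_{F(x)}X_0$
$$
   N(dF(w),w')=h\int d_xB(w)\,db_0(w')\,d\mu_x .
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
   |N(dF(w),w')|\le h\,H'(w,w)^{1/2}H(w',w')^{1/2}.
\end{equation}
We take determinants and use $\det H'\le n^{-n}$ together with Theorem~\ref{thm:bcg}. This gives
\begin{equation}\label{eq:jac}
   |\Jac F|\le h^n\,\frac{(\det H')^{1/2}(\det H)^{1/2}}{\det N}\le1 .
\end{equation}
The map $F$ descends to a surjective map $M\to M_0$, so
$$\Vol(M_0)\le\int_M|\Jac F|\le\Vol(M).$$
By \eqref{eq:vol}, equality holds in \eqref{eq:jac} at every point. Therefore $H'=\frac1n\Id$,
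$H=\frac1n\Id$, and $\det N=(h/n)^n$. Since $\tr N=h$, we get $N=\frac hn\Id$. Now \eqref{eq:cs} shows that
$\|dF\|\le1$, and as $|\Jac F|=1$, the differential $dF$ is isometric everywhere. Thus $F$ is a local isometry
between complete simply connected manifolds. It is therefore an isometry, and $M$ is isometric to $M_0$. \qed

\subsection{Proof of Theorem~\ref{thm:isom} for $n=2$}

Theorem~\ref{thm:bcg} is not available for surfaces. We use instead a classical argument based on the Riccati
equation and the Gauss--Bonnet formula. We may assume that $M$ is orientable, and we regard $U$ as a
nonnegative function on $T^1M$. The surface $M_0$ has curvature $-h^2$.

The diffeomorphism $y_\xi$ in \eqref{eq:y} takes the field $v(\cdot,\xi)$, whose divergence is $-U$, to the
corresponding field on $X_0$, whose divergence is $-h$. Let $j(v)=|\Jac y_{v^+}|(\pi v)$. This is a smooth
positive function on $T^1M$, and comparing the divergences and using \eqref{eq:riccati} we get
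$$
   U=h+(\log j)',\qquad U'=U^2+K .
$$

Let $\nu$ be the Liouville probability measure. By the ergodic theorem, a nonnegative continuous function $f$
has a time average $f^*\in[0,\infty]$ almost everywhere, and $\int f^*d\nu=\int f\,d\nu$. For almost every $v$
there are times $t_k\to\infty$ with $\varphi^{t_k}v\to v$. Integrating the two equations over $[0,t_k]$ gives
$U^*=h$ and $(U^2)^*=(-K)^*$. Hence
\begin{equation}\label{eq:moments}
   \int U\,d\nu=h,\qquad \int U^2\,d\nu=-\frac1{\Vol(M)}\int_MK .
\end{equation}

The surfaces $M$ and $M_0$ are homotopy equivalent, so $M$ has finite topological type. If $M$ is noncompact and
$A(t)$ is the area of a ball of radius $t$ with fixed center, then
$$\lim_{t\to\infty}\frac{2A(t)}{t^2}=2\pi\chi(M)-\int_MK ,$$
where the value $+\infty$ is allowed \cite[Theorem 5.2.1]{SST}. The area is finite, so the limit is zero. Thus the
Gauss--Bonnet formula holds whether or not $M$ is compact, and by \eqref{eq:vol}
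$$\int_MK=2\pi\chi(M_0)=-h^2\Vol(M).$$
Now \eqref{eq:moments} gives $\int(U-h)^2d\nu=0$. So $U\equiv h$, and $K\equiv-h^2$. \qed

\subsection{Proof of Corollary~\ref{cor:hyp}}

By \eqref{eq:rough}, the bijection $y_\xi\colon X\to X_0$ changes distances by at most $4\delta$. Hence $X$ is
Gromov hyperbolic. The diffeomorphism $\Phi$ preserves endpoints and commutes with the flows, so any two points
of $S$ are joined by a unique geodesic of $X$. For the same reason the endpoint map $e$ is a submersion
everywhere. As we saw in Section~\ref{ss:smooth}, this means that every vector is regular. \qed

\end{document}
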